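\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\LCP}{\mathrm{LCP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Approx}{\textsc{Approx}}
\newcommand{\Attempt}{\textsc{Attempt}}
\newcommand{\Search}{\textsc{Search}}

\title[Smoothed analysis of P-matrix linear complementarity problems]{Smoothed analysis of P-matrix linear complementarity problems and of generalized ham-sandwich cuts}
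\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The P-matrix linear complementarity problem (P-LCP) stands today where games on graphs stood until very recently: an answer always exists, pivoting finds it, and no polynomial-time algorithm is known. After solving deterministic discounted and mean-payoff games in smoothed polynomial time, Loff and Skomra asked whether the same can be done for P-LCP and for other problems in $\mathsf{UEOPL}$.

We show that it can. Take an \emph{arbitrary} matrix and vector, and perturb their entries independently. We give a deterministic algorithm that, in polynomial time with high probability, finds an exact solution of the perturbed problem or a non-positive principal minor of the perturbed matrix. The proof does not show that perturbed inputs are well conditioned. Instead, it uses ill-conditioning observed on other inputs to obtain an exact certificate for the given one.

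We also prove that Lemke's algorithm makes polynomially many pivots in expectation on perturbed inputs that are P-matrices, and that the $\alpha$-Ham-Sandwich problem for full-dimensional point sets has smoothed complexity polynomial in the dimension. Finally, we show that perturbing only the vector and the diagonal of the matrix leaves P-LCP as hard as in the worst case.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Complementarity problems and ham-sandwich cuts}

Given $M\in\R^{n\times n}$ and $q\in\R^n$, the linear complementarity problem $\LCP(M,q)$ asks for a vector $z$ such that
\[
z\ge0,\qquad Mz+q\ge0,\qquad \ip{z}{Mz+q}=0 .
\]
We call $M$ a \emph{P-matrix} if all its principal minors are positive. These are exactly the matrices for which every $q$ gives a unique solution \cite{STW}. Recognizing them is $\mathsf{coNP}$-complete \cite{Coxson}, so an algorithm cannot be expected to check this hypothesis. The standard formulation, due to Megiddo \cite{Megiddo}, is therefore a total search problem.

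\begin{quote}
\textbf{P-LCP.} Given any $M$ and $q$, find a solution of $\LCP(M,q)$ or a set $S\subseteq[n]$ with $\det M_{SS}\le0$.
\end{quote}

This problem lies in the class $\mathsf{UEOPL}$ \cite{FGMS}. It contains the minimization of a strictly convex quadratic over the orthant, and discounted and simple stochastic games reduce to it \cite{GR,JS,TwoChoices}. Those games are now covered by OpenAI's polynomial-time algorithm for $\ell_\infty$ contractions (see \cite{Fearnley}). To our knowledge, the complexity of P-LCP remains open.

A second problem in $\mathsf{UEOPL}$ comes from geometry \cite{CCM}. Finite sets $P_1,\dots,P_n\subset\R^n$ are \emph{well separated} if, for every nonempty $I\subsetneq[n]$, the convex hulls of $\bigcup_{i\in I}P_i$ and $\bigcup_{i\notin I}P_i$ are disjoint. Write $c_p=(p,1)$, and fix integers $1\le\alpha_i\le|P_i|$. An \emph{$\alpha$-cut} consists of points $p_i\in P_i$ and a vector $x\in\R^{n+1}$ such that $\det(c_{p_1},\dots,c_{p_n},x)>0$ and, for each $i$, the number $\ip{c_{p_i}}{x}$ is zero and is the $\alpha_i$-th smallest of the numbers $\ip{c_p}{x}$, $p\in P_i$. Thus it is an oriented hyperplane that cuts off a prescribed number of points from each set. Well-separated sets in general position have exactly one $\alpha$-cut for each $\alpha$ \cite{BHJ,SZ}.

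\begin{quote}
\textbf{$\alpha$-Ham-Sandwich.} Given any $P_1,\dots,P_n$ and $\alpha$, find an $\alpha$-cut or a set $I$ for which the two convex hulls intersect.
\end{quote}

\subsection{Two algorithmic paradigms: pivoting and Newton steps}

The counterpart of the simplex method for complementarity problems is Lemke's algorithm \cite{Lemke}. It solves every instance with a P-matrix, but it can take exponentially many pivots, even on triangular matrices \cite{Murty}.

Interior-point methods run in time polynomial in the input size and in a condition number of $M$ called the \emph{handicap} \cite{KMNY}, which can be exponentially large. E.-Nagy and V\'egh \cite{NV} replace the handicap by its best value over diagonal rescalings; see also \cite{MVV} for recent work on Newton steps. Ill\'es, Nagy, and Terlaky \cite{INT} allow an arbitrary matrix, and their algorithm may stop with a proof that the handicap exceeds a given bound. This does not solve P-LCP, because a P-matrix can have a large handicap.

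\subsection{Smoothed analysis and the previous results for games}

Spielman and Teng \cite{ST} proved that a simplex method takes expected polynomial time when all the constraints of a linear program receive a small Gaussian perturbation. For Lemke's algorithm there are older average-case bounds, which assume a distribution invariant under sign changes \cite{AM,Todd}. For general complementarity problems, the smoothed analogue is unlikely to hold: bimatrix games have no smoothed polynomial algorithm unless $\mathsf{PPAD}$ can be solved in randomized polynomial time \cite{CDT}.

Loff and Skomra gave smoothed polynomial algorithms for deterministic discounted and mean-payoff games, first on ergodic graphs \cite{LS24} and then on all graphs \cite{LS26}. Asadi, Chatterjee, and Luo \cite{ACL} independently treated all graphs, with bounds in expectation. Both \cite{LS24} and \cite{LS26} ask whether such results extend to other problems in $\mathsf{UEOPL}$, and they single out P-LCP.

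\subsection{Our main results}

We answer this question positively. In the first three theorems, a \emph{perturbed input} is obtained from arbitrary numbers in $[-1,1]$ by adding to each an independent Gaussian with mean $0$ and standard deviation $\rho\in(0,1]$. As in \cite{LS26}, we count arithmetic operations.

\begin{theorem}[first main theorem]\label{thm:main}
There is a deterministic algorithm for P-LCP with the following property. For every $\eps\in(0,1)$, on a perturbed input $(M,q)$ it halts within $\poly(n,1/\rho,1/\eps)$ operations with probability at least $1-\eps$. It returns an exact solution of $\LCP(M,q)$ or a non-positive principal minor of $M$.
\end{theorem}

Neither the original matrix nor the perturbed one is assumed to be a P-matrix. The full statement, Theorem~\ref{thm:general}, allows any independent entries of bounded density. It also covers the generalized complementarity problem of Cottle and Dantzig \cite{CD}.

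When the perturbed matrix is a P-matrix, the classical algorithm is already efficient.

\begin{theorem}[second main theorem]\label{thm:lemke}
Let $L$ be the number of pivots of Lemke's algorithm, with covering vector $\ones$, on a perturbed input $(M,q)$. Then
\[
\E\bigl[L\cdot 1_{\{M\text{ is a P-matrix}\}}\bigr]=O(n^4/\rho^2+n^5).
\]
\end{theorem}

\begin{theorem}[third main theorem]\label{thm:ham}
There is a deterministic algorithm for $\alpha$-Ham-Sandwich with the following property. On a perturbed input with $m$ points in total and at least $n+1$ points in each set, it halts within $\poly(m,1/\rho,1/\eps)$ operations with probability at least $1-\eps$, for every $\eps\in(0,1)$.
\end{theorem}

In \cite{LS24,LS26,ACL} only the rewards are perturbed, and these enter the complementarity problem through $q$. One might hope to perturb only $q$ here as well, and perhaps also to increase the diagonal of $M$, since both changes preserve the P-property. Our last result shows that this would settle the worst case.

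\begin{theorem}\label{thm:limits}
Suppose that one of the following holds.
\begin{enumerate}
\item Some algorithm solves $\LCP(M,q)$ in $\poly(n)$ operations with probability at least $1/2$ whenever all entries lie in $[-1,1]$, the off-diagonal entries are fixed, the entries of $q$ and of the diagonal are independent with densities at most $8$, and $M$ is always a P-matrix.
\item The dependence on $\rho$ in Theorem~\ref{thm:main} can be made polynomial in $\log(1/\rho)$.
\end{enumerate}
Then every rational instance with a P-matrix can be solved by a randomized algorithm whose expected number of operations is polynomial in the bit size of the instance.
\end{theorem}

\subsection{Our results versus \cite{LS26}}

Loff and Skomra define a condition number, prove that it is small on perturbed inputs, and bound their algorithms in terms of it. For P-LCP, the natural condition number is $\max_S\|M_{SS}^{-1}\|$. When $M$ is not a P-matrix, nothing keeps its $2^n$ principal minors away from zero, and we have no polynomial bound on this number. Nor can we treat the minors met by an algorithm as fixed, since the algorithm chooses them after seeing the noise. Our contributions deal with this as follows.

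\begin{description}
\setlength\itemsep{0.4em}
\item[Contribution 1] We give a procedure that, with high probability, finds an exact solution or a nearly singular matrix. Rounding an approximate solution requires an isolation argument in the style of \cite{BV,LS24}, in which a random coefficient is compared with a threshold that does not depend on it. Such thresholds usually come from an optimal value or a unique solution, and we have neither. Our procedure computes the threshold by solving the problem with one row deleted. If the two computations disagree, their difference exposes a nearly singular matrix.

\item[Contribution 2] We turn near-singularity into an exact certificate. A barely positive minor proves nothing about the input on which it was found. However, it is an affine function of each entry, so it is negative on a half-line of \emph{other} inputs that starts very close by. We therefore vary one entry at a time along a grid, rerun the procedure, and test every minor it reports on the true input. Among the grid points whose half-lines point in a given direction, all but the first are settled by the first. This is the main new idea, and it needs no union bound over minors.

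\item[Contribution 3] We bound the number of pivots of Lemke's algorithm by the total variation of $n$ auxiliary paths. Counting pivots through length and a random right-hand side goes back to Kelner and Spielman \cite{KS}. We then use the fact that P-matrices form an interval in each entry. Convexity plays a similar role in the smoothed analysis of condition numbers for linear programming \cite{DST}.

\item[Contribution 4] For ham-sandwich cuts, we replace the variation of one entry by shrinking every set towards its centroid, and we keep track of orientations.
\end{description}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces a class of equations that contains all our problems, together with two standard numerical tools. Sections~\ref{sec:attempt} and~\ref{sec:search} prove Theorem~\ref{thm:main}. Sections~\ref{sec:lemke}, \ref{sec:ham}, and~\ref{sec:limits} prove Theorems~\ref{thm:lemke}, \ref{thm:ham}, and~\ref{thm:limits}.

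\section{Preliminaries}\label{sec:prelim}

An \emph{operation} is an arithmetic operation, a square root, or a comparison of real numbers. All events defined by a bounded number of operations are Borel. We write $\|\cdot\|$ for the Euclidean norm and its operator norm.

For a matrix $J$ with no more rows than columns, let $s(J)=\min_{\|y\|=1}\|y^\top J\|$. We call $J$ \emph{$\delta$-singular} if $s(J)<\delta$. Symmetric Gaussian elimination on $JJ^\top-\delta^2I$ tests this and, if it holds, gives a unit vector $y$ with $\|y^\top J\|<\delta$. If $D$ is square and $\|D'-D\|<s(D)$, then $\det D$ and $\det D'$ have the same sign. If $D$ is invertible and $E_{ij}$ is a matrix unit, then
\begin{equation}\label{eq:rankone}
\det(D+tE_{ij})=\bigl(1+t(D^{-1})_{ji}\bigr)\det D .
\end{equation}

\subsection{Rank systems}

\begin{definition}[Rank system]
A \emph{rank system} consists of disjoint nonempty finite sets $B_1,\dots,B_n$, called \emph{blocks}, an affine function $\ell_a(x)=\ip{c_a}{x}+b_a$ for each \emph{row} $a\in\bigcup_iB_i$, and integers $1\le\alpha_i\le|B_i|$. It defines the map $F$ with
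\[
F_i(x)=\text{the $\alpha_i$-th smallest of the numbers }\ell_a(x),\ a\in B_i .
\]
A \emph{solution} is a zero of $F$. The system is \emph{square} if $x\in\R^n$, and \emph{normalized} if all coefficients lie in $[-1,1]$. We let $m$ be an upper bound on the number of rows and on the number of variables.
\end{definition}

\begin{definition}[Policies and mixed matrices]
A \emph{policy} $\pi$ selects a row $\pi(i)\in B_i$ in each block, and $C^\pi$ is the matrix with rows $c_{\pi(1)},\dots,c_{\pi(n)}$. A matrix is \emph{mixed} if, for each $i$, its $i$-th row lies in the convex hull of $\{c_a:a\in B_i\}$. In a square system, a \emph{violation} is a policy with $\det C^\pi\le0$.
\end{definition}

In a normalized system, the vectors $c_a$ and the mixed matrices have norm at most $m$. In a square system we allow block $B_i$ to contain one \emph{fixed} row, whose function is $x_i$. All other rows are \emph{free}. Only the coefficients of free rows, including their constant terms, will be random.

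\begin{example}\label{ex:lcp}
Let block $i$ consist of the fixed row $x_i$ and the free row $(Mx+q)_i$, with $\alpha_i=1$. The solutions are those of $\LCP(M,q)$. If $\pi$ selects the free row exactly for $i\in S$, then $\det C^\pi=\det M_{SS}$. Allowing several free rows per block gives the problem of \cite{CD}. The optimality equations of a discounted game also form a rank system, with $\alpha_i=1$ for one player and $\alpha_i=|B_i|$ for the other.
\end{example}

\begin{lemma}\label{lem:secant}
Given $x$ and $x'$, we can compute in $\poly(m)$ operations a mixed matrix $J$ with $F(x)-F(x')=J(x-x')$.
\end{lemma}
\begin{proof}
An order statistic is monotone and commutes with adding a constant to all its arguments. Hence $F_i(x)-F_i(x')$ lies between the smallest and the largest of the numbers $\ip{c_a}{x-x'}$, $a\in B_i$. A suitable convex combination of the two extreme vectors $c_a$ is the $i$-th row of $J$.
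\end{proof}

\subsection{Smoothing and path following}

We smooth $F$ by quadratic regularization, as in \cite{Nesterov}. What matters is that the Jacobian remains a mixed matrix.

\begin{lemma}\label{lem:smooth}
For every normalized system and $\zeta\in(0,1]$ there is a differentiable map $\tilde F$, computable together with its Jacobian $\tilde J$ in $\poly(m)$ operations, such that:
\begin{enumerate}
\item $\|\tilde F(x)-F(x)\|\le\zeta$ for all $x$;
\item $\tilde J(x)$ is a mixed matrix, and $\tilde J$ is $(m^3/\zeta)$-Lipschitz;
\item if all $b_a$ vanish, then $\|\tilde J(x)x-\tilde F(x)\|\le\zeta$ for all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mu=2\zeta/m$. For $y\in\R^k$ and an integer $0\le r\le k$, let
\[
g_r(y)=\min\Bigl\{\ip{p}{y}+\frac\mu2\|p\|^2 : p\in[0,1]^k,\ \sum_ap_a=r\Bigr\}.
\]
This exceeds the sum of the $r$ smallest coordinates of $y$ by a number in $[0,\mu k/2]$. The minimizer $p^r(y)$ is the gradient of $g_r$. It is the projection of $-y/\mu$ onto a convex set, so it is $(1/\mu)$-Lipschitz. Its coordinates are the numbers $(\theta-y_a)/\mu$ clipped to $[0,1]$, where $\theta$ is chosen so that they sum to $r$; such a $\theta$ can be found by sorting. In particular $p^r\ge p^{r-1}$, so $p^r-p^{r-1}$ is a probability vector.

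Define $\tilde F_i(x)$ by applying $g_{\alpha_i}-g_{\alpha_i-1}$ to $(\ell_a(x))_{a\in B_i}$. Then $\tilde J$ is mixed. The $i$-th coordinate of the vector in (1), and of the vector in (3), is at most $\mu|B_i|/2$ in absolute value. These bounds sum to at most $\zeta$. Finally, the $i$-th row of $\tilde J$ is Lipschitz with constant $(2/\mu)\sum_{a\in B_i}\|c_a\|^2$, and these constants sum to at most $2m^2/\mu=m^3/\zeta$.
\end{proof}

The next lemma is the usual analysis of Newton continuation.

\begin{lemma}\label{lem:newton}
Let $G\colon\R^k\times[0,1]\to\R^k$ have Jacobian $D$ with respect to $x$, and let $G(x_0,0)=0$. Let $\Lambda\ge1$, $\delta\in(0,1]$, and $0<\xi\le\delta^2/(2\Lambda)$. Suppose that $D$ is $\Lambda$-Lipschitz in each of $x$ and $t$. Suppose also that $G(x,\cdot)$ is $\Lambda$-Lipschitz for every $x$ within distance $1$ of the set $\{x':\min_t\|G(x',t)\|\le\xi\}$.

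Then at most $\lceil2\Lambda/\xi\rceil$ Newton steps find $(x,t)$ with $\|G(x,t)\|\le\xi$ such that either $D(x,t)$ is $\delta$-singular, or $t=1$ and $\det D(x,1)$ has the sign of $\det D(x_0,0)$.
\end{lemma}
\begin{proof}
Let $K=\lceil2\Lambda/\xi\rceil$ and $t_j=j/K$, and suppose that $\|G(x_j,t_j)\|\le\xi$. Stop if $j=K$ or if $D_j=D(x_j,t_j)$ is $\delta$-singular. Otherwise put $x_{j+1}=x_j-D_j^{-1}G(x_j,t_j)$. This step has length at most $\xi/\delta\le1$. Therefore
\[
\|G(x_{j+1},t_{j+1})\|\le\frac{\Lambda\xi^2}{2\delta^2}+\frac\Lambda K\le\frac{3\xi}4,
\qquad
\|D_{j+1}-D_j\|\le\frac{\Lambda\xi}\delta+\frac\Lambda K\le\frac{3\delta}4 .
\]
Thus the residual bound and the sign of the determinant are preserved.
\end{proof}

\section{Finding a solution or a nearly singular matrix}\label{sec:attempt}

In this section we show that a random square system can be solved exactly, unless a nearly singular mixed matrix turns up along the way. We start with approximate solutions.

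\begin{lemma}\label{lem:approx}
There is a deterministic procedure $\Approx$ that, given a normalized square system and $\delta,\eta\in(0,1]$, returns a $\delta$-singular mixed matrix or a point $x$ with $\|F(x)\|\le\eta$. It uses $\poly(m,1/\delta,1/\eta)$ operations.
\end{lemma}
\begin{proof}
Take $\zeta=\eta/2$ in Lemma~\ref{lem:smooth}. Apply Lemma~\ref{lem:newton} to $G(x,t)=\tilde F(x)-(1-t)\tilde F(0)$, with $x_0=0$, $\Lambda=m^3/\zeta$, and $\xi=\min\{\eta/2,\delta^2/(2\Lambda)\}$. Its hypotheses hold because $\|\tilde F(0)\|\le m+1/2\le\Lambda$.
\end{proof}

To round an approximate solution, we make its active rows vanish. This can fail only if two rows are nearly tied, and in that case one of them can be removed.

\begin{definition}[Deletion]
Let $a\in B_i$ be a free row. A \emph{deletion of $a$} is a rank system obtained by removing $a$ and giving block $i$ the rank $\alpha_i$ or $\alpha_i-1$, provided that this rank lies between $1$ and $|B_i|-1$. There are at most $2m$ deletions. Their mixed matrices are also mixed matrices of the original system.
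\end{definition}

\begin{lemma}\label{lem:tie}
Consider a normalized system, not necessarily square, and let $\delta\in(0,1]$. Suppose that $\|F(x)\|\le\eta$ and $\|x^*-x\|\le\eta/\delta$, and that a policy $\pi$ satisfies $\ell_{\pi(i)}(x)=F_i(x)$ and $\ell_{\pi(i)}(x^*)=0$ for all $i$. If $F(x^*)\ne0$, then there are a free row $a$ and a deletion $F'$ of $a$ with
\[
|\ell_a(x)|\le3m\eta/\delta,\qquad\|F'(x)\|\le3m\eta/\delta .
\]
\end{lemma}
\begin{proof}
Choose $i$ with $F_i(x^*)\ne0$. Sort $B_i$ by the values at $x$, with $\pi(i)$ in position $\alpha_i$. Between $x$ and $x^*$, the difference of any two rows changes by at most $2m\eta/\delta$. If each neighbor of $\pi(i)$ in this order differed from it by more than this amount, then $\pi(i)$ would still be in position $\alpha_i$ at $x^*$. That would give $F_i(x^*)=0$.

So $\pi(i)$ and one of its neighbors differ by at most $2m\eta/\delta$ at $x$. They occupy positions $r$ and $r+1$ for some $r\in\{\alpha_i-1,\alpha_i\}$. At least one of them is free; call it $a$. After $a$ is removed, the other occupies position $r$. The deletion with rank $r$ satisfies both bounds.
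\end{proof}

The procedure $\Attempt(\delta)$ takes a normalized square system and works as follows.
\begin{enumerate}
\item Put $\eta=\delta^3/(7m^2)$. Run $\Approx$ on $F$ and on every deletion $F'$. If some run returns a $\delta$-singular matrix, return that matrix.
\item Let $x$ be the point found for $F$, and choose $\pi$ with $\ell_{\pi(i)}(x)=F_i(x)$ for all $i$. If $C^\pi$ is $\delta$-singular, return it.
\item For each deletion $F'$, with its point $x'$, compute a mixed matrix $J$ with $F'(x)-F'(x')=J(x-x')$. If $J$ is $\delta$-singular, return it.
\item Solve the equations $\ell_{\pi(i)}(x^*)=0$, $i\in[n]$. Return $x^*$ if $F(x^*)=0$, and \emph{give up} otherwise.
\end{enumerate}
It uses $\poly(m,1/\delta)$ operations on every normalized input.

\begin{proposition}\label{prop:attempt}
Suppose that the coefficients of the free rows are independent, with densities at most $\phi$. Then the probability that the system is normalized and $\Attempt(\delta)$ gives up is at most $4m\phi\delta$.
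\end{proposition}
\begin{proof}
Suppose that it gives up. Step (2) gives $\|x^*-x\|\le\eta/\delta$, so Lemma~\ref{lem:tie} provides a row $a$ and a deletion $F'$. Let $x'$ be the point found for $F'$. By step (3),
\[
\|x-x'\|\le\frac{\|F'(x)\|+\|F'(x')\|}\delta\le\frac{4m\eta}{\delta^2}.
\]
Consequently,
\[
|\ip{c_a}{x'}+b_a|\le\frac{3m\eta}\delta+\frac{4m^2\eta}{\delta^2}\le\delta .
\]
For each fixed deletion, the point $x'$ is computed without reading row $a$. Conditionally on all coefficients other than $b_a$, the last inequality therefore has probability at most $2\phi\delta$. A union bound over the deletions finishes the proof.
\end{proof}

\section{From nearly singular matrices to exact certificates}\label{sec:search}

We first pass from a mixed matrix to a policy.

\begin{lemma}\label{lem:pure}
Consider a normalized square system, let $0<\delta\le1/n$, and put $h=n^2\delta$. From a $\delta$-singular mixed matrix we can compute, in $\poly(m)$ operations, a policy $\pi$ that is a violation, or becomes one when a single coefficient of a free row is changed by $h$ or by $-h$.
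\end{lemma}
\begin{proof}
Call the matrix $J$. There are $i,j$ and $|t|<n\delta$ with $\det(J+tE_{ij})=0$. Indeed, we can take $t=0$ if $J$ is singular. Otherwise $J^{-1}$ has an entry of absolute value greater than $1/(n\delta)$, and we use \eqref{eq:rankone}.

The expression $\det(J+tE_{ij})$ is affine in each row of $J$. Replace these rows one at a time, each by the vector $c_a$ from its block that minimizes the expression. The value never increases, so we obtain a policy with $\det(C^\pi+tE_{ij})\le0$.

Suppose that $\det C^\pi>0$. By \eqref{eq:rankone}, the inverse of $C^\pi$ has an entry of absolute value greater than $1/(n\delta)\ge1$. Let $S$ be the set of blocks in which $\pi$ selects a free row. Listing the indices of $S$ first, we have
\[
C^\pi=\begin{pmatrix}A&A'\\0&I\end{pmatrix},\qquad
(C^\pi)^{-1}=\begin{pmatrix}A^{-1}&-A^{-1}A'\\0&I\end{pmatrix}.
\]
The entries of $A'$ lie in $[-1,1]$, so $A^{-1}$ has an entry of absolute value greater than $1/h$. By \eqref{eq:rankone}, changing the transposed entry of $A$ by $h$ or by $-h$ makes the determinant negative.
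\end{proof}

The next lemma is the heart of the proof. The functions $f_u$ in it may depend on $u$ in an arbitrary measurable way, so an algorithm may choose them after reading its whole input.

Fix $h>0$. The \emph{neighbors} of $u\in[-1,1]^N$ are the points $u+jhe_k\in[-1,1]^N$, where $k\in[N]$ and $j\in\mathbb Z$. They include $u$, and there are at most $N(2/h+1)$ of them.

\begin{lemma}\label{lem:lines}
Let $U\subseteq[-1,1]^N$ be a Borel set. For each $u\in U$, let $f_u\colon\R^N\to\R$ be affine in each coordinate separately, with $(u,v)\mapsto f_u(v)$ Borel. Suppose that for every $u\in U$ the function $f_u$ is non-positive at $u$ or at one of the points $u\pm he_k$. Call $u$ \emph{refuted} if $f_v(u)\le0$ for some neighbor $v\in U$ of $u$.

If $u$ has independent coordinates with densities at most $\phi$, then
\[
\Prob(u\in U\text{ and $u$ is not refuted})\le2N\phi h .
\]
\end{lemma}
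\begin{proof}
For $k\in[N]$ and $\sigma\in\{-1,1\}$, let $Z_{k,\sigma}$ be the set of unrefuted $u\in U$ with $f_u(u+\sigma he_k)\le0$. An unrefuted $u\in U$ satisfies $f_u(u)>0$, so these $2N$ sets cover the event.

Let $u\in Z_{k,\sigma}$. The affine function $t\mapsto f_u(u+t\sigma he_k)$ is positive at $0$ and non-positive at $1$. Hence it is non-positive for all $t\ge1$. It follows that every point $u+j\sigma he_k$ of the cube, with $j$ a positive integer, is refuted by its neighbor $u$.

Thus, on each line parallel to $e_k$, no two points of $Z_{k,\sigma}$ are congruent modulo $h$. Cutting the line into intervals of length $h$ and translating them onto one another shows that this section of $Z_{k,\sigma}$ has Lebesgue measure at most $h$. Conditioning on the other coordinates gives $\Prob(u\in Z_{k,\sigma})\le\phi h$.
\end{proof}

Now identify a square system with the vector $u\in\R^N$ of coefficients of its free rows, so that $N\le2m^2$. For normalized $u$ and $\delta\le1/n$, the procedure $\Search(\delta)$ works as follows.
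\begin{enumerate}
\item Run $\Attempt(\delta)$ on $u$. If it finds a solution, return it.
\item Put $h=n^2\delta$ and run $\Attempt(\delta)$ on every neighbor $v$ of $u$. Whenever it returns a matrix, apply Lemma~\ref{lem:pure} to the system $v$ to obtain a policy $\pi_v$.
\item If some $\pi_v$ is a violation \emph{for the system $u$}, return it. Otherwise, fail.
\end{enumerate}

\begin{theorem}\label{thm:general}
There is a deterministic algorithm whose output, on a square rank system, is a solution or a violation, and which has the following property. Suppose that the coordinates of $u$ are independent, with densities at most $\phi$, where $\phi\ge1$. For all $R\ge1$ and $\eps\in(0,1)$, the probability that $\|u\|_\infty\le R$ and the algorithm uses more than $\poly(m,\phi,R,1/\eps)$ operations is at most $\eps$.
\end{theorem}
\begin{proof}
The procedure $\Search(\delta)$ uses $\poly(m,1/\delta)$ operations, and any answer it returns is correct. Let $U$ be the set of normalized inputs on which $\Attempt(\delta)$ returns a matrix. For $v\in U$, let $f_v(u)$ be the determinant of $C^{\pi_v}$ in the system $u$. By Lemma~\ref{lem:pure}, these functions satisfy the hypotheses of Lemma~\ref{lem:lines}.

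If $\Search(\delta)$ fails, then either $\Attempt(\delta)$ gives up on $u$, or $u$ lies in $U$ and is not refuted. Proposition~\ref{prop:attempt} and Lemma~\ref{lem:lines} give
\begin{equation}\label{eq:failure}
\Prob\bigl(u\text{ is normalized and }\Search(\delta)\text{ fails}\bigr)\le4m\phi\delta+2N\phi n^2\delta\le8m^4\phi\delta .
\end{equation}

Dividing $u$ by a positive number preserves the sign of every $\ell_a(x)$ and of every $\det C^\pi$. Hence it preserves solutions and violations. In stage $k=1,2,\dots$, the algorithm runs $\Search(2^{-k}/n)$ on those of the vectors $u,u/2,\dots,u/2^k$ that are normalized. It stops at the first answer.

Let $R'$ be the power of two in $[R,2R)$, and let $k$ be the least integer with $2^k\ge16m^4\phi R/\eps$. If $\|u\|_\infty\le R$, then stage $k$ includes $u/R'$. The coordinates of this vector have densities at most $2R\phi$. By \eqref{eq:failure}, the probability that $\|u\|_\infty\le R$ and this run fails is at most $\eps$. The first $k$ stages use $\poly(m,2^k)$ operations.
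\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Example~\ref{ex:lcp}, with $\phi=1/\rho$ and $R=1+\sqrt{2\ln(4N/\eps)}$. The Gaussian tail bound gives $\Prob(\|u\|_\infty>R)\le\eps/2$. Apply Theorem~\ref{thm:general} with $\eps/2$.
\end{proof}

\section{Probabilistic analysis of Lemke's algorithm}\label{sec:lemke}

We recall how the algorithm behaves on a P-matrix \cite[Sections 4.4 and 4.5]{CPS}. We may assume nondegeneracy, which holds almost surely because $q$ has a density. Let $z(t)$ be the unique solution of $\LCP(M,q+t\ones)$, and let $w(t)=Mz(t)+q+t\ones$. The map $z$ is continuous and piecewise affine. On a piece with support $S$, its derivative on $S$ is $-M_{SS}^{-1}\ones$.

Lemke's algorithm follows this path from large $t$ down to $t=0$. Every pivot except the last arrives at a new value $t>0$ at which $z_i(t)=w_i(t)=0$ for some $i$. Each support occurs on an interval of values of $t$, so $L\le2^n$.

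\begin{proposition}\label{prop:lemke}
Let the entries of $M$ and $q$ be independent, with densities at most $\phi$, where $\phi\ge1$. Let $\mathcal A$ be the event that they all lie in $[-1,1]$ and $M$ is a P-matrix. Then $\E[L\cdot1_{\mathcal A}]\le5n^4\phi^2$.
\end{proposition}
\begin{proof}
If $M$ is a P-matrix, let $X_{jk}$ be the maximum of $|(M_{SS}^{-1})_{kj}|$ over the sets $S$ that contain $j$ and $k$. Otherwise let $X_{jk}=0$.

First fix a P-matrix $M$ with entries in $[-1,1]$, and an index $i$. Let $z^i(t)$ be the solution of $\LCP(M,q+t\ones)$ with row and column $i$ removed, and put
\[
\psi_i(t)=t+\sum_{j\ne i}M_{ij}z^i_j(t).
\]
This piecewise affine function does not depend on $q_i$, and $|\psi_i'|\le1+\sum_{j,k}X_{jk}$. If $z_i(t)=w_i(t)=0$, then uniqueness shows that $z(t)$ agrees with $z^i(t)$ outside $i$. Hence $\psi_i(t)=-q_i$. On $\mathcal A$ such a $t$ is at most $1$, since $z(t)=0$ and $w(t)>0$ for $t>1$.

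Condition also on the entries of $q$ other than $q_i$. An affine piece of $\psi_i$ takes the value $-q_i$ with probability at most $\phi$ times the length of its image. So the expected number of $t\in[0,1]$ with $\psi_i(t)=-q_i$ is at most $\phi\int_0^1|\psi_i'|$. Summing over $i$ gives
\[
\E[L\cdot1_{\mathcal A}\mid M]\le1+n\phi\Bigl(1+\sum_{j,k}\min\{X_{jk},2^n\}\Bigr),
\]
where the truncation is allowed because $L\le2^n$.

Now fix all entries of $M$ except $M_{jk}$. Each principal minor is affine in $M_{jk}$, so the values of this entry that make $M$ a P-matrix form an interval. If $X_{jk}>y$, then by \eqref{eq:rankone} a change of less than $1/y$ in this entry makes a minor vanish. So $M_{jk}$ lies in the interval and within $1/y$ of an endpoint. Thus $\Prob(X_{jk}>y)\le2\phi/y$, and
\[
\E\min\{X_{jk},2^n\}\le1+\int_1^{2^n}\frac{2\phi}y\,dy\le1+2n\phi .
\]
Therefore $\E[L\cdot1_{\mathcal A}]\le1+n\phi+n^3\phi+2n^4\phi^2\le5n^4\phi^2$.
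\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lemke}]
Let $N=n^2+n$ and $R=1+\rho\sqrt{2n+2\ln(2N)}$. Some entry exceeds $R$ in absolute value with probability at most $e^{-n}$. This event contributes at most $2^ne^{-n}\le1$ to the expectation. Dividing $(M,q)$ by $R$ only rescales the parameter $t$. Proposition~\ref{prop:lemke} then applies with $\phi=R/\rho=1/\rho+O(\sqrt n)$.
\end{proof}

\section{Generalized ham-sandwich cuts}\label{sec:ham}

We view a configuration $P=(P_1,\dots,P_n)$ of $m$ points as a rank system in $n+1$ variables. Its blocks are the sets $P_i$, and all its rows $\ell_p(x)=\ip{c_p}{x}$ are free. Thus $F(tx)=tF(x)$ for $t\ge0$. The procedures below are run only on normalized configurations, with $0<\delta\le1/2$. We write $[J;x]$ for the square matrix obtained by appending the row $x^\top$ to $J$.

\subsection{Approximate cuts}

\begin{lemma}\label{lem:scan}
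Call a pair $(J,y)$ \emph{admissible} if $J$ is mixed, $\|y\|\ge\delta$, and $\|Jy\|\le\delta^2/2$.
\begin{enumerate}
\item If $(J,y)$ is admissible and $J$ is not $\delta$-singular, then $s([J;y])>\delta/2$.
\item Suppose that $\det[J;y]$ is positive at the start of a polygonal path of admissible pairs and non-positive at its end. Sample the path, including its ends, so that consecutive matrices $[J;y]$ differ by at most $\delta/2$ in norm. Then some sampled $J$ is $\delta$-singular.
\end{enumerate}
\end{lemma}
\begin{proof}
The Gram matrix of the rows of $[J;y]$ differs from $\operatorname{diag}(JJ^\top,\|y\|^2)$ by a matrix of norm $\|Jy\|$. In case (1), its eigenvalues are therefore at least $\delta^2/2$. If (2) failed, then by (1) consecutive samples would have determinants of the same sign.
\end{proof}

\begin{definition}[Approximate cut]
An \emph{$\eta$-approximate cut} of $F$ is a pair $(J,x)$ with $J$ mixed, $\|x\|=1$, $\|F(x)\|\le\eta$, $\|Jx\|\le\eta$, and $\det[J;x]>0$. For a deletion of $F$, we allow $J$ to be any mixed matrix of $F$.
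\end{definition}

\begin{lemma}\label{lem:cut}
For $0<\eta\le\delta^2/4$, we can find a $\delta$-singular mixed matrix or an $\eta$-approximate cut in $\poly(m,1/\eta)$ operations.
\end{lemma}
\begin{proof}
Let $C$ be the matrix of the policy that selects the first point of each set. Return $C$ if it is $\delta$-singular. Otherwise let $x_0$ be the unit vector with $Cx_0=0$ and $\det[C;x_0]>0$. Take $\zeta=\eta/4$ in Lemma~\ref{lem:smooth}, and put
\[
G(x,t)=\Bigl((1-t)Cx+t\tilde F(x),\ \tfrac12(\|x\|^2-1)\Bigr).
\]
Its Jacobian is $[J;x]$, where $J=(1-t)C+t\tilde J(x)$ is mixed. Apply Lemma~\ref{lem:newton} with threshold $\delta/2$, $\Lambda=2m^3/\zeta$, and $\xi=\min\{\eta/4,\delta^2/(8\Lambda)\}$. Its condition on $G(x,\cdot)$ concerns only points with $\|x\|\le3$, where $\|\partial_tG\|\le6m+1\le\Lambda$.

At the resulting point we have $\|x\|\ge1/2$, and Lemma~\ref{lem:smooth}(3) gives $\|Jx\|\le\xi+\zeta\le\eta/2$. If $[J;x]$ is $(\delta/2)$-singular, then $J$ is $\delta$-singular by Lemma~\ref{lem:scan}(1). Otherwise $t=1$, the determinant is positive, and $\|F(x)\|\le\eta/2$. We return $(J,x/\|x\|)$.
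\end{proof}

The next lemma is an algorithmic form of the uniqueness of $\alpha$-cuts.

\begin{lemma}\label{lem:twocuts}
Let $(J,x)$ and $(J',x')$ be $(\delta^2/4)$-approximate cuts of the same system, with $\|x-x'\|>2\delta$. Then we can find a $\delta$-singular mixed matrix in $\poly(m,1/\delta)$ operations.
\end{lemma}
\begin{proof}
Let $\eta=\delta^2/4$, $K=\lceil2m/\eta\rceil$, $t_k=k/K$, and $y_k=(1-t_k)x-t_kx'$. Since $x$ and $x'$ are unit vectors, the segment from $x$ to $-x'$ stays at distance at least $\|x-x'\|/2>\delta$ from the origin. Lemma~\ref{lem:secant} gives mixed matrices $J_k$ with
\[
J_ky_k=F((1-t_k)x)-F(t_kx')=(1-t_k)F(x)-t_kF(x').
\]
Hence $\|J_ky_k\|\le\eta$ and $\|J_ky_{k+1}\|\le\eta+2m/K\le2\eta$. Consider the polygonal path through
\[
(J,x),\ (J_0,y_0),\ (J_0,y_1),\ (J_1,y_1),\ \dots,\ (J_K,y_K),\ (J',-x').
\]
Each segment changes only one component of the pair. So the product of the two components is affine along the segment, and has norm at most $2\eta$. The path is therefore admissible. Its determinant starts positive and ends negative, and Lemma~\ref{lem:scan}(2) applies.
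\end{proof}

\begin{proposition}\label{prop:hamattempt}
There is a procedure that, in $\poly(m,1/\delta)$ operations, returns an $\alpha$-cut, returns a $\delta$-singular mixed matrix, or gives up. For a perturbed configuration, the probability that it is normalized and the procedure gives up is at most $10m^3\delta/\rho$.
\end{proposition}
\begin{proof}
The procedure stops as soon as it meets a $\delta$-singular mixed matrix. Put $\eta=\delta^3/(12m)$, and compute an $\eta$-approximate cut $(J,x)$. Choose $\pi$ with $C^\pi x=F(x)$, and test whether $C^\pi$ is $\delta$-singular. If $\det[C^\pi;x]\le0$, apply Lemma~\ref{lem:scan}(2) to the segment from $(J,x)$ to $(C^\pi,x)$.

Otherwise let $x^*$ be the orthogonal projection of $x$ onto $\ker C^\pi$. Then $\|x^*-x\|\le\eta/\delta$ and $\det[C^\pi;x^*]=\det[C^\pi;x]>0$. If $F(x^*)=0$, we have an $\alpha$-cut. If not, compute an $\eta$-approximate cut $(J',x')$ of every deletion $F'$. Apply Lemma~\ref{lem:twocuts} to $F'$ if $\|F'(x)\|\le\delta^2/4$ and $\|x-x'\|>2\delta$. Give up if no deletion qualifies.

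Suppose that we give up. Since $3m\eta/\delta=\delta^2/4$, Lemma~\ref{lem:tie} gives a point $p$ and a deletion of $p$ whose vector $x'$ satisfies
\[
|\ip{c_p}{x'}|\le\delta^2/4+2m\delta\le3m\delta .
\]
For a fixed deletion, $x'=(v,v_0)$ is computed without reading $p$. Some other point $p'$ has $|\ip{c_{p'}}{x'}|\le\eta$. Hence $1\le\|v\|+|v_0|\le\eta+(1+\sqrt n)\|v\|$, and so $\|v\|\ge1/(2m)$. Conditionally on the other points, $\ip{c_p}{x'}$ is thus Gaussian with standard deviation at least $\rho/(2m)$. The displayed inequality has probability at most $5m^2\delta/\rho$, and there are at most $2m$ deletions.
\end{proof}

\subsection{Shrinking the sets}

Call $P$ \emph{$\theta$-thick} if $\sum_{p\in P_i}\ip{c_p}{x}^2\ge\theta^2$ for all $i$ and all unit vectors $x$. This can be tested in $\poly(m)$ operations.

\begin{lemma}\label{lem:thick}
If each set has at least $n+1$ points, then a perturbed configuration is normalized but not $\theta$-thick with probability at most $m^2\theta/\rho$.
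\end{lemma}
\begin{proof}
Select $n+1$ points in each set. Consider a selected point $p$, and condition on the other $n$ selected points of its set, which we may assume lie in $[-1,1]^n$. A unit vector $(v,v_0)$ orthogonal to their rows has $|v_0|\le\sqrt n\|v\|$, so $\|v\|\ge1/\sqrt{n+1}$. Hence $c_p$ is within $\theta\sqrt{n+1}$ of the span of those rows with probability at most $(n+1)\theta/\rho$.

There are $n(n+1)\le m$ such events. If none occurs, then each square matrix of selected rows has an inverse whose columns have norm less than $1/(\theta\sqrt{n+1})$. Its least singular value is then at least $\theta$.
\end{proof}

For $\tau\ge0$, let $P^\tau$ be obtained by shrinking each $P_i$ towards its centroid by the factor $e^{-\tau}$. This preserves normalization, and $(P^\tau)^{\tau'}=P^{\tau+\tau'}$.

\begin{lemma}\label{lem:shrink}
Let $P$ be $\theta$-thick, $0<h\le1$, $\tau\ge h$, and $\delta\le h\theta/(2m)$. Let $J$ be a mixed matrix of $P^\tau$, and let $y$ be a unit vector with $\|y^\top J\|<\delta$. Then $I=\{i:y_i>0\}$ is a nonempty proper subset of $[n]$, and the convex hulls of $\bigcup_{i\in I}P_i$ and $\bigcup_{i\notin I}P_i$ intersect.
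\end{lemma}
\begin{proof}
Otherwise there is a unit vector $x$ with $\ip{c_p}{x}\ge0$ on the first union and $\ip{c_p}{x}\le0$ on the second. (If one union is empty, take $x=\pm e_{n+1}$.) Let $\bar c_i$ be the average of the vectors $c_p$, $p\in P_i$. Thickness gives $|\ip{\bar c_i}{x}|\ge\theta/m$. The $i$-th row of $J$ is $(1-e^{-\tau})\bar c_i$ plus a nonnegative combination of the same vectors. Therefore
\[
y^\top Jx\ge(1-e^{-h})\frac\theta m\sum_i|y_i|\ge\frac{h\theta}{2m}\ge\delta,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ham}]
Suppose first that $\eps$ and $\rho$ are known. Divide all coordinates by $1+\sqrt{2\ln(2mn/\eps)}$, and write $\rho$ again for the new standard deviation. This gives an equivalent problem, which is normalized with probability at least $1-\eps$. Put
\[
\theta=\frac{\eps\rho}{m^2},\qquad K=\Bigl\lceil\frac1\eps\Bigr\rceil,\qquad h=\frac{\eps\rho}{mK},\qquad
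\delta=\min\Bigl\{\frac{h\theta}{2m},\frac{\eps\rho}{10m^3}\Bigr\}.
\]
Check that $P$ is normalized and $\theta$-thick. Run the procedure of Proposition~\ref{prop:hamattempt} on $P^{kh}$ for $k=0,\dots,K$. We succeed if it finds a cut for $k=0$. By Lemma~\ref{lem:shrink}, we also succeed if it returns a matrix for some $k\ge1$.

Let $U$ be the set of normalized configurations on which the procedure returns a matrix, and let
\[
Z=\{Q\in U: Q^{kh}\notin U\text{ for }k=1,\dots,K\}.
\]
By Proposition~\ref{prop:hamattempt} and Lemma~\ref{lem:thick}, we fail with probability at most $3\eps+\Prob(P\in Z)$. The events $P^{kh}\in Z$, for $k=0,\dots,K-1$, are pairwise disjoint. So one of them has probability at most $1/K\le\eps$.

It remains to compare the laws of $P$ and $P^\tau$. Shrinking is a linear map of $\R^{mn}$ that multiplies one subspace by $e^{-\tau}$ and fixes its orthogonal complement. The mean of $P$ has squared norm at most $mn$. By the formula for Gaussian measures, the Kullback--Leibler divergence of the law of $P^\tau$ from that of $P$ is at most
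\[
\frac{mn\tau^2}{2\rho^2}+\frac{mn}2\bigl(e^{-2\tau}-1+2\tau\bigr)\le\frac{2m^2\tau^2}{\rho^2}.
\]
By Pinsker's inequality, their total variation distance is at most $m\tau/\rho$. This is at most $\eps$ for $\tau\le Kh$. Hence $\Prob(P\in Z)\le2\eps$, and we fail with probability at most $5\eps$.

Every answer is correct, and the analysis remains valid if the parameters are chosen using a lower bound on $\rho$. We can therefore use $2^{-j}$ in place of both $\eps$ and $\rho$, for $j=1,2,\dots$, until an answer is found.
\end{proof}

\section{Weaker perturbations and the worst case}\label{sec:limits}

The idea behind Theorem~\ref{thm:limits} is to pass each variable through a chain of amplifiers. This makes the noise in the diagonal and in $q$ negligible.

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
Let $(M,q)$ be a rational instance of bit size $\lambda$, scaled to have entries in $[-1,1]$. Suppose that $M$ is a P-matrix, let $z^*$ be the solution, and let $F$ be the map of Example~\ref{ex:lcp}. The determinant of a mixed matrix is a convex combination of principal minors, so it is at least $2^{-\poly(\lambda)}$. Cramer's rule and Lemma~\ref{lem:secant} give $\|z-z^*\|_\infty\le2^{\poly(\lambda)}\|F(z)\|_\infty$ for every $z$. Since $z^*$ has polynomial bit size, for a suitable $K=\poly(\lambda)$ we can recover it by continued fractions from any $z$ with
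\begin{equation}\label{eq:accuracy}
\|F(z)\|_\infty\le4^{-K}(1+\|z\|_\infty).
\end{equation}
It suffices to find such a $z$ with constant probability, because we can verify $z^*$ and restart.

Under assumption (2), perturb $(M,q)$ with $\rho=2^{-\poly(\lambda)}$. For a large enough polynomial, with probability at least $3/4$ the new matrix is a P-matrix and the new solution satisfies \eqref{eq:accuracy}. Run the assumed algorithm with $\eps=1/4$.

Under assumption (1), consider the problem with variables $y_{j,r}$, for $0\le j\le n$ and $0\le r\le K$, in which $y_{j,r}$ is complementary to $w_{j,r}$, where
\begin{align*}
w_{0,0}&=d_{0,0}\,y_{0,0}+b_{0,0},\\
w_{i,0}&=d_{i,0}\,y_{i,0}+\sum_{j=1}^nM_{ij}\,y_{j,K}+q_i\,y_{0,K}+b_{i,0}&&(i\ge1),\\
w_{j,r}&=d_{j,r}\,y_{j,r}-y_{j,r-1}+b_{j,r}&&(r\ge1).
\end{align*}
Choose the $d_{j,r}$ uniformly in $[1/8,1/4]$, choose $b_{0,0}$ uniformly in $[-1,-7/8]$, and choose the other $b_{j,r}$ uniformly in $[0,1/8]$, all independently.

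Its matrix is always a P-matrix. To see this, take a principal submatrix. The indices with $j=0$ split off as a triangular block with positive diagonal. Among the remaining indices, those with $r\ge1$ also form a triangular block with positive diagonal. Its Schur complement has the form $D+M_{SS}\Gamma$, with $D$ and $\Gamma$ diagonal and $D_{jj}=d_{j,0}$. Here $\Gamma_{jj}=\prod_{r\ge1}d_{j,r}^{-1}$ if the whole $j$-th chain is present, and $\Gamma_{jj}=0$ otherwise. Thus
\[
\det(D+M_{SS}\Gamma)=\sum_{T\subseteq S}\det M_{TT}\prod_{j\in T}\Gamma_{jj}\prod_{j\in S\setminus T}D_{jj}>0 .
\]

So the assumed algorithm finds the solution $y$ with probability at least $1/2$. For $r\ge1$ we have $y_{j,r}=\max\{0,y_{j,r-1}-b_{j,r}\}/d_{j,r}$, and hence
\[
y_{j,r}-\tfrac16\ge4\bigl(y_{j,r-1}-\tfrac16\bigr).
\]
Since $y_{0,0}\ge7/2$, this gives $y_{0,K}\ge4^K$. It also gives $y_{i,0}\le1/6+4^{-K}y_{i,K}$. Put $z_i=y_{i,K}/y_{0,K}$. Then
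\[
\frac{w_{i,0}}{y_{0,K}}=(Mz+q)_i+\beta_i,\qquad
0\le\beta_i=\frac{d_{i,0}\,y_{i,0}+b_{i,0}}{y_{0,K}}\le4^{-K}(1+z_i).
\]
If $z_i>0$, then $y_{i,0}>0$, and so $w_{i,0}=0$. Thus $\min\{z_i,(Mz+q)_i+\beta_i\}=0$ for all $i$, which implies \eqref{eq:accuracy}.
\end{proof}

\section{Conclusion and future work}

We showed that P-LCP, as a total search problem, can be solved in smoothed polynomial time, as can $\alpha$-Ham-Sandwich for full-dimensional sets. We did not settle the worst-case complexity of either problem. The following questions also remain.

\medskip\noindent\textbf{1.} Our noise affects every entry of $M$, including the zeros, so our theorems do not contain the results of \cite{LS26,ACL} on games. Is P-LCP solvable in smoothed polynomial time when only the nonzero entries are perturbed? Theorem~\ref{thm:limits} does not cover this model. The lower bounds of Christ and Yannakakis \cite{CY} show that such perturbations need not help a particular pivoting method.

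\medskip\noindent\textbf{2.} Theorems~\ref{thm:main} and~\ref{thm:ham} hold with high probability, like the bounds of \cite{LS26}, and their polynomials have large degree. Can the total problems be solved in expected polynomial time, with a bound close to that of Theorem~\ref{thm:lemke}?

\medskip\noindent\textbf{3.} On an arbitrary perturbed matrix, does Lemke's algorithm by itself reach a solution, or a basis with a non-positive minor, after polynomially many pivots?

\medskip\noindent\textbf{4.} Lemma~\ref{lem:lines} applies to any search problem whose certificates are inequalities that are affine in each input coordinate. Which other total search problems can be treated in this way?

\end{document}
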